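\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\ran}{ran}
\newcommand{\ff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\MM}{\mathbb M}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thrm}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{rem}{Remark}
\newtheorem*{ntt}{Notation}
\numberwithin{equation}{section}

\begin{document}
\title[The Krein--Milman property in $C(\Omega)$ and in lattices]{On the Krein--Milman property for subsets of $C(\omega^{\omega^{\omega}})$ and of Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed convex bounded non-dentable subset of $C(\omega^{\omega^\omega})$ with the Krein--Milman property. This solves a problem of Pavlakos and Petrakis and gives an exact threshold: the RNP and the KMP are equivalent on the subsets of $C(\Omega)$, $\Omega$ compact, if and only if the derived set of $\Omega$ of order $\omega^\omega$ is empty. We also prove that the two properties are equivalent on the subsets of a $\sigma$-order complete Banach lattice if and only if its norm is order continuous.
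\end{abstract}
\maketitle

\section*{Introduction}

A closed convex bounded set with the Radon--Nikod\'ym property (RNP) has the Krein--Milman property (KMP). The question of the converse goes back to Diestel; see \cite{LM}, \cite{Al} for recent accounts. The converse holds for dual spaces \cite{HM} and for Banach lattices \cite{BT}. The local question asks for which spaces $X$ it holds for every closed convex bounded subset of $X$. We then say that the two properties are \emph{equivalent on the subsets of $X$}. The basic tool here is the following.

\begin{thrm}[Schachermayer \cite{S}]
A strongly regular closed convex bounded set with the KMP has the RNP.
\end{thrm}

The local equivalence is known in spaces with an unconditional basis or an unconditional skipped blocking decomposition (\cite{S}, \cite{RW}), and in the positive cone of $L^1$ \cite{AD1}. The result closest to the present paper concerns spaces without such unconditional structure.

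\begin{thrm}[Pavlakos--Petrakis \cite{PP}]
For every $k\in\mathbb N$ the RNP and the KMP are equivalent on the subsets of $C(\omega^{\omega^k})$.
\end{thrm}

Their proof finds, inside a given non-dentable set, a non-dentable set with the point of continuity property (PCP). An unpublished example of Odell, reported in \cite{PP}, shows that this cannot always be done in $C(\omega^{\omega^\omega})$. Pavlakos and Petrakis leave open whether the equivalence itself holds in $C(\omega^{\omega^a})$ for $a\ge\omega$. They single out these spaces, together with $L^1$, as the test cases for the local question. We show that the equivalence fails at the first ordinal not covered by their theorem.

Our main results are the following.

\smallskip
\emph{Theorem \ref{main1}}: \textit{The space $C(\omega^{\omega^\omega})$ contains a closed convex bounded non-dentable set with the KMP.}

\smallskip
\emph{Theorem \ref{main2}}: \textit{Let $\Omega$ be a compact Hausdorff space. The RNP and the KMP are equivalent on the subsets of $C(\Omega)$ if and only if $\Omega^{(\omega^\omega)}=\varnothing$. In particular they are equivalent on the subsets of $C(\alpha)$ if and only if $\alpha<\omega^{\omega^\omega}$.}

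\smallskip
\emph{Theorem \ref{main3}}: \textit{The RNP and the KMP are equivalent on the subsets of every order continuous Banach lattice. Among $\sigma$-order complete Banach lattices this characterizes order continuity.}

\smallskip
Theorem \ref{main3} covers $L^1$, and also lattices such as $c_0(L^1)$ which contain $c_0$. Theorem \ref{main1} is necessarily a statement about sets, since every infinite-dimensional closed subspace of $C(\alpha)$ contains $c_0$.

The positive results come from one principle, proved in Section 1. If $K$ has the KMP and fails the RNP, then every operator into an order continuous lattice, or into $C(\omega^{\omega^k})$, is compact on some non-RNP subset of $K$.

The set of Theorem \ref{main1} is defined in Section 2. It consists of probability measures on the Cantor set. If a closed convex subset had no extreme point, each of its points would start a divergent martingale. In Sections 3 and 4 we use such a martingale to move the point, by an arbitrarily small amount in norm, so that a fixed portion of its mass is detected by what we call a rigid system of functionals. A rigid system still detects this mass after a small part of it is deleted, so the next portion can be detected on an almost disjoint set. In Section 5 a category argument repeats this until more mass has been detected than a probability measure has.

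Several ingredients are borrowed. Representing the convex hull of a bush by measures on its branches comes from \cite{B}, \cite{RW}, \cite{AD1}, and the induction on $k$ in Theorem \ref{compact} follows \cite{PP}. Sets of measures normed by Schreier-admissible functionals appear in \cite{AD2}, where a separability argument related to our Lemma \ref{pairing} is also used. The coding is that of Maurey and Rosenthal \cite{MR}, with vectors entering the code as in \cite{AMa}. The estimates of Section 3 are modelled on the rapidly increasing sequences of \cite{Sl}, \cite{GM}, and Schreier sums of growing averages are used in \cite{AMo}. Lemma \ref{edgar} adapts an argument of Edgar \cite{E}. Results on singular parts of martingales in the spirit of Lemma \ref{tame}(i) can be found in \cite{ASW}.

\section*{Preliminaries}

\textit{RNP and related properties.}

All spaces are real. Let $K$ be closed, convex and bounded. It has the RNP if and only if all its non-empty subsets are dentable, and this is determined by its separable closed convex subsets. It has the KMP if and only if each of its non-empty closed convex subsets has an extreme point. See \cite{Bo} for these facts.

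The PCP implies strong regularity. So if $K$ has the KMP and fails the RNP, it fails the PCP by Schachermayer's theorem. In that case there are $\delta>0$ and a non-empty $W\subset K$ such that every $x\in W$ is in the weak closure of $\{y\in W:\|y-x\|>\delta\}$ (see \cite{B}, \cite{PP}).

Let $\mathcal A$ be a finitely branching tree, and let $S_a$ be the set of immediate successors of $a\in\mathcal A$. A bounded family $(x_a)_{a\in\mathcal A}$ is a \emph{$\delta$-approximate bush} if $\|x_b-x_a\|>\delta$ for $b\in S_a$ and $x_a$ is within $\eps_{|a|}$ of $\co\{x_b:b\in S_a\}$, where $\sum\eps_n<\delta/4$. Its closed convex hull fails the RNP.

\smallskip
\textit{The spaces $C(\alpha)$.}

We write $C(\alpha)=C([1,\alpha])$, and $\Omega^{(\gamma)}$ for the derived set of order $\gamma$. If $\gamma$ is countable, $\Omega$ is compact metrizable and $\Omega^{(\gamma)}$ has at most one point, then $\Omega$ is homeomorphic to $[1,\alpha]$ for some $\alpha\le\omega^\gamma$, so $C(\Omega)$ embeds in $C(\omega^\gamma)$ \cite[\S8]{Se}. By \cite{BP}, the space $Z=C(\omega^{\omega^k})$ is isomorphic to $(\sum\oplus Z)_0$, and $C(\omega^{\omega^{k+1}})$ is isomorphic to a $c_0$-sum of spaces each isomorphic to $Z$.

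The Schreier family $\mathcal S_0$ consists of the subsets of $\{1,2,\dots\}$ with at most one element. The family $\mathcal S_{k+1}$ consists of $\varnothing$ and the unions $F_1\cup\dots\cup F_n$ with $n\le F_1<\dots<F_n$ and $F_i\in\mathcal S_k$. These families increase with $k$. Each is compact in the pointwise topology, and $\mathcal S_k^{(\omega^k+1)}=\varnothing$ \cite{AA}.

\smallskip
\textit{Step functions and measures.}

Let $\Delta=\{0,1\}^{\mathbb N}$ with its Haar measure, and let $\Delta_n$ be the set of its $2^n$ cells of generation $n$. A \emph{step function} is a function constant on the cells of some $\Delta_n$. We identify it with the measure having this density. Let $\mathcal Q$ be the countable set of rational-valued step functions. Haar functions are normalized in the supremum norm.

The set of probability measures on $\Delta$ is denoted by $\mathcal P(\Delta)$. We write $\|\cdot\|_1$ both for the variation norm and for the $\ell_1$-norm of a finite vector, and we put $f(x)=\int f\,dx$.

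For a measure $x$, let $P_nx$ be the step function of generation $n$ which gives the cells of $\Delta_n$ the same mass as $x$. Put $d_0=P_0$ and $d_n=P_n-P_{n-1}$. For a step function $f$, let $\spec f=\{n:d_nf\ne0\}$, and let $\ran f$ be the smallest interval containing $\spec f$. We write $f\succ n$ if $P_nf=0$. Step functions are \emph{successive} if the ranges of the non-zero ones are disjoint and increasing. For an interval $I$ put $If=\sum_{n\in I}d_nf$. Then $\|If\|_\infty\le2\|f\|_\infty$, and $(If)(x)=f(Ix)$ for every step function $x$.

We shall use the Jankov--von Neumann theorem \cite[18.1]{K}: a Borel subset of a product of two Polish spaces has a universally measurable selection on its projection.

\section{Operators which are compact on a non-dentable subset}

\begin{dfn}
Let $K\subset X$ be closed, convex and bounded. An operator $J:X\to Y$ is \emph{tame on $K$} if one can assign, to each finite (possibly empty) sequence $Q_1,\dots,Q_{n-1}$ of finite subsets of $K-K$, a weak neighbourhood $U(Q_1,\dots,Q_{n-1})$ of $0$ so that the following holds. If $Q_n\subset U(Q_1,\dots,Q_{n-1})$ and $z_n\in\co(Q_n\cup\{0\})$ for all $n$, and $\sum Jz_n$ converges, then every subseries of $\sum Jz_n$ with bounded partial sums converges.
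\end{dfn}

\begin{lem}\label{tame}
The operator $J$ is tame on $K$ in each of the following cases.
\begin{itemize}
\item[(i)] $Y=L^1(\Delta)$.
\item[(ii)] $Y$ is an order continuous Banach lattice continuously included as an ideal in $L^1(\mu)$, $\mu$ a probability, and $J(K)$ is relatively compact in $L^1(\mu)$.
\item[(iii)] $Y=(\sum\oplus Y_j)_0$ and each coordinate projection of $J(K)$ is relatively compact.
\end{itemize}
\end{lem}

\begin{proof}
(i) By a gliding hump argument we can choose the neighbourhoods so that, up to summable errors, $Jz_n=e_n$ with $\spec e_n\subset(k_{n-1},k_n]$. Thus $(e_n)$ is a martingale difference sequence. Put $r_n=\sum_{i>n}e_i$, so that $\|r_n\|_1\to0$. The partial sums $u_n$ of a bounded subseries converge almost everywhere to some $u\in L^1$, by Doob's theorem.

Burkholder's inequality \cite{Bu} says that a transform $(g_m)$ of a martingale $(f_m)$ by multipliers in $[-1,1]$ satisfies $t\,\PP(\sup|g_m|>t)\le c\sup\|f_m\|_1$, with $c$ absolute. Let $v$ be a step function. For large $n$ the function $w=|v-u_n|$ is constant on the cells of $\Delta_{k_n}$. Applying the inequality on each cell with $t=w/2$, we get
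\[
\int_{\{|u-u_n|>w/2\}}w\le2c\|r_n\|_1 .
\]
On the complementary set $w\le2|u-v|$. Hence $\limsup\|v-u_n\|_1\le2\|u-v\|_1$. Since $v$ is arbitrary, $u_n\to u$ in norm.

(ii) By compactness, a suitable weak neighbourhood makes $\|Jz_n\|_{L^1}$ as small as we wish. By order continuity, for fixed $q\in Y_+$ we have $\||z|\wedge q\|_Y\to0$ as $\|z\|_{L^1}\to0$. Taking $q=\sum_{i<n}\sum_{y\in Q_i}|Jy|$, we can ensure that $\||Jz_n|\wedge|Jz_i|\|_Y<4^{-n}$ for $i<n$. The functions
\[
\operatorname{sgn}(Jz_n)\Big(|Jz_n|-\sum_{i\ne n}|Jz_n|\wedge|Jz_i|\Big)^+
\]
are disjoint and differ from $Jz_n$ by summable errors. A convergent series of disjoint terms converges unconditionally.

(iii) A gliding hump argument makes the $Jz_n$ disjointly supported, up to summable errors.
\end{proof}

\begin{prop}\label{principle}
Suppose that $K$ has the KMP and fails the RNP, and that $J$ is tame on $K$. Then there is a closed convex $L\subset K$ failing the RNP such that $J(L)$ is relatively compact.
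\end{prop}

\begin{proof}
We may assume that $X$ is separable. Suppose that there is no such $L$.

\emph{Step 1: a criterion for convergence.} Fix $\eta>0$ and put $A_0=K\times\mathbb N$. Let $A_{\gamma+1}$ consist of those $(x,i)\in A_\gamma$ for which $x$ is in the weak closure of
\[
\{y:(y,i+1)\in A_\gamma,\ \|y-x\|>\eta,\ \|Jy-Jx\|<2^{-i}\},
\]
and take intersections at limit ordinals. If these sets stabilized at a non-empty set, Mazur's theorem would give an $\eta$-approximate bush in $K$ with $\|Jx_b-Jx_a\|<2^{-|a|}$ for $b\in S_a$. Its image under $J$ is totally bounded, so its closed convex hull could serve as $L$.

Hence each $(x,i)$ has a rank, the last $\gamma$ with $(x,i)\in A_\gamma$. There is also a weak neighbourhood $V(x,i,\eta)$ of $0$ such that $(y,i+1)$ has smaller rank than $(x,i)$ whenever $y\in K$, $y-x\in V(x,i,\eta)$, $\|y-x\|>\eta$ and $\|Jy-Jx\|<2^{-i}$. Put $V_n(x)=\bigcap_{i,j\le n}V(x,i,1/j)$. We obtain:
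\begin{itemize}
\item[$(*)$] If $(u_n)\subset K$, $u_m-u_n\in V_n(u_n)$ for all $m>n$, and $(Ju_n)$ converges, then $(u_n)$ converges.
\end{itemize}
Indeed, otherwise there are $j\le n_1<n_2<\cdots$ with $\|u_{n_{i+1}}-u_{n_i}\|>1/j$ and $\|Ju_{n_{i+1}}-Ju_{n_i}\|<2^{-i}$. For $\eta=1/j$ the ranks of the pairs $(u_{n_i},i)$ would decrease strictly.

\emph{Step 2: a bush.} Take $W$ and $\delta$ as in the Preliminaries. We build $(x_a)_{a\in\mathcal A}\subset W$, treating the vertices $a_1=\varnothing,a_2,\dots$ one at a time in order of length. At step $n$ we choose the successors of $a_n$ so that the vectors $y_b=x_b-x_{a_n}$, $b\in S_{a_n}$, have norm greater than $\delta$ and have a convex combination of norm less than $2^{-n}$. By Mazur's theorem the set $Q_n$ of these vectors can be placed in any prescribed weak neighbourhood of $0$.

For a probability $\mu$ on the branches of $\mathcal A$, let $\mu(b)$ be the mass of the branches through $b$. When $\mu(b)>0$, let $\mu^b$ be $\mu$ conditioned on these branches. Put
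\[
z_n(\mu)=\sum_{b\in S_{a_n}}\mu(b)y_b,\qquad s_n(\mu)=x_\varnothing+\sum_{i\le n}z_i(\mu).
\]
Then $s_n(\mu)=\sum\mu(b)x_b\in K$, where the sum is over the vertices which are terminal after step $n$. In particular the maps $s_n$ are uniformly Lipschitz for the variation norm. Call $\mu$ \emph{convergent} if $s(\mu)=\lim s_n(\mu)$ exists. The convergent measures form a convex set which is closed in variation.

After step $n$ fix a finite set $G_n$ of probability vectors on $S_{a_n}$ such that every probability vector is within $2^{-n}$, in $\ell_1$, of a member of $G_n$ with no larger support. Call $\mu$ a \emph{grid measure} if $(\mu(b)/\mu(a_n))_{b\in S_{a_n}}\in G_n$ whenever $\mu(a_n)>0$. We prescribe the neighbourhoods so that:
\begin{itemize}
\item[(a)] $Q_n\subset U(Q_1,\dots,Q_{n-1})$;
\item[(b)] $s_m(\mu)-s_n(\mu)\in V_n(s_n(\mu))$ for grid measures $\mu$ and $m>n$;
\item[(c)] if $\mu_j\to\mu$ weak$^*$, the $\mu_j$ are convergent and $s(\mu_j)\to x$ in norm, then $\mu$ is convergent and $s(\mu)=x$.
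\end{itemize}
For (b), note that $s_n$ takes finitely many values on grid measures, all known after step $n$. Choose a convex weak neighbourhood $V'_n$ of $0$ inside $V_n(x)$ for all these values $x$, and require $Q_m\subset2^{-m}V'_n$ for $m>n$.

For (c), embed $X$ in a space with a basis. Arrange that $\|y-R_ny\|<2^{-n}$ for $y\in Q_n$, where the $R_n$ are the basis projections onto consecutive intervals partitioning $\mathbb N$. The map $r(\mu)=x_\varnothing+\sum(z_n(\mu)-R_nz_n(\mu))$ is weak$^*$ to norm continuous. Thus $\sum_nR_nz_n(\mu_j)\to x-r(\mu)$. Comparing coordinates gives $x-r(\mu)=\sum_nR_nz_n(\mu)$, which is (c).

\emph{Step 3: if $\mu$ is convergent, so is every $\mu^b$.} Apart from finitely many terms, $\sum\mu(b)z_n(\mu^b)$ is a subseries of $\sum z_n(\mu)$, and it has bounded partial sums. By (a), $(Js_n(\mu^b))$ converges. Convex combinations of the $\mu^b$ are dense in variation among the probabilities $\mu'\ll\mu$, so $(Js_n(\mu'))$ converges for all of these. By (b) and $(*)$, every grid measure $\mu'\ll\mu$ is convergent.

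Starting from $\mu^{a_n}$, round the conditional probabilities at $a_n,a_{n+1},\dots$ in turn to members of $G_n,G_{n+1},\dots$. This gives a grid measure $\mu'\ll\mu$ within $2^{1-n}$ of $\mu^{a_n}$. Each $\mu^b$ is a convex combination of measures $\mu^{a_n}$ with all $n$ as large as we wish. Hence $\mu^b$ is convergent.

\emph{Step 4.} The set $\{s(\mu):\mu\text{ convergent}\}$ is a convex subset of $K$, closed by (c). It is non-empty, since the small convex combinations chosen in Step 2 define a convergent measure. Let $x=s(\mu)$ be an extreme point. As $\mu=\sum_{|b|=l}\mu(b)\mu^b$ for each $l$, Step 3 gives $s(\mu^b)=x$ whenever $\mu(b)>0$. Along a branch in the support of $\mu$, the $\mu^b$ tend to a Dirac measure, which is then convergent by (c). This is impossible because $\|y_b\|>\delta$ for all $b$.
\end{proof}

\begin{thm}\label{compact}
Let $K\subset X$ have the KMP and fail the RNP. Let $Y$ be an order continuous Banach lattice or one of the spaces $C(\omega^{\omega^k})$, $k<\omega$. For every operator $J:X\to Y$ there is a closed convex $L\subset K$ failing the RNP such that $J(L)$ is relatively compact. In particular the RNP and the KMP are equivalent on the subsets of $Y$.
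\end{thm}

\begin{proof}
We may assume that $X$ and $Y$ are separable. A separable order continuous lattice has a weak unit, so it is continuously included as a dense ideal in some $L^1(\mu)$ with $\mu$ a probability \cite[1.b.14]{LT}. This $L^1(\mu)$ is separable and embeds in $L^1(\Delta)$. Apply Proposition \ref{principle} twice, first with Lemma \ref{tame}(i) and then with Lemma \ref{tame}(ii).

For $C(\omega^{\omega^k})$ we use induction, the case $k=0$ being that of $c_0$. Let $Z=C(\omega^{\omega^k})$ and $Y=(\sum\oplus Y_j)_0$, with isomorphisms $R_j:Y_j\to Z$ of norm one. They define $R:Y\to(\sum\oplus Z)_0\cong Z$. The inductive hypothesis for $RJ$ gives a non-RNP subset of $K$ on which every coordinate of $J$ is compact. Now use Lemma \ref{tame}(iii) and Proposition \ref{principle}.

For the last assertion take $J$ to be the identity, and recall that compact convex sets have the RNP.
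\end{proof}

\section{A convex set of measures in $C(\omega^{\omega^\omega})$}

Our norming functionals will be sums of pieces, each living on a bounded number of small cells. This will allow us to delete the pieces which meet a given set.

\begin{dfn}
Let $k,T\ge1$. A \emph{$(k,T)$-system} is a family $\ff=(f_s)$ of step functions, indexed by the tuples $s=(s_1,\dots,s_k)\in\Delta_T^k$, such that
\[
f_s\succ T,\qquad f_s=0\text{ outside }s_1\cup\dots\cup s_k,\qquad|\ff|:=\sum_s|f_s|\le1 .
\]
Its \emph{combinations} are the functions $\sum_s\eps_sf_s$ with $|\eps_s|\le1$, and $Z(\ff)$ is the set of all of them. We write $\Sigma\ff=\sum_sf_s$ and $\ff(x)=(f_s(x))_s$.
\end{dfn}

We \emph{coarsen} $\ff$ to a $(k,T')$-system, $T'\le T$, by adding together the $f_s$ whose tuples refine the same tuple in $\Delta_{T'}^k$. If $V$ is a union of cells of $\Delta_T$, we \emph{cut $\ff$ off $V$} by replacing $f_s$ with $0$ whenever some $s_i\subset V$. The resulting system vanishes on $V$. Neither operation enlarges $Z(\ff)$ or $|\ff|$. For $j<k$, a $(j,T)$-system is regarded as a $(k,T)$-system by repeating the last cell, the other entries being $0$.

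For a positive measure $\pi$ on $\Delta^k$, put $\pi^T=(\pi(s_1\times\dots\times s_k))_{s\in\Delta_T^k}$, and let $\bar\pi$ be the sum of the $k$ marginals of $\pi$. The tuples deleted in cutting off $V$ have total $\pi$-mass at most $\bar\pi(V)$.

Let $\MM=\{4,16,2^{16},\dots\}$, where the successor of $m$ is $2^m$. For $m\in\MM$, and with $m'$ running over $\MM$,
\begin{equation}\label{lac}
\sum_{m'}\frac1{m'}\le\frac12,\qquad\sum_{m'\ge m}\frac1{m'}\le\frac2m,\qquad\sum_{m'<m}m'\le2\log_2m\le m .
\end{equation}
Fix an injection $\sigma$ into $\MM$, defined on the finite sequences $(N,u_0,\dots,u_i)$ with $N\ge1$, $i\ge0$ and $u_j\in\mathcal Q$, such that
\[
\sigma(N,u_0,\dots,u_i)\ge N\max\big(\{1\}\cup\spec u_0\cup\dots\cup\spec u_i\big).
\]

\begin{dfn}
Let $W$ be a set of step functions containing $0$.

For $m\in\MM$, an \emph{$m$-average over $W$} (an average of \emph{size} $m$) is a function
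\[
g=\frac1m\sum_{l=1}^mh_l,\qquad h_l=\sum_{p=1}^mf_{lp},\qquad\|h_l\|_\infty\le1,
\]
where the $f_{lp}\in W$ are successive in lexicographic order.

An \emph{$N$-special sum over $W$} is a sum $g_1+\dots+g_N$ of successive elements of $W$ which has a \emph{code} $u_0,\dots,u_N\in\mathcal Q$. This means that, for each $i$, the function $g_i$ is a $\sigma(N,u_0,\dots,u_{i-1})$-average over $W$ and $|g_i(u_i)|\le1/N$.
\end{dfn}

Let $W_1$ consist of the functions $\eps h$, where $|\eps|\le1$ and $h$ is a Haar function or the constant $1$. Let $W_{k+1}$ consist of $W_k$ and all functions $If$, where $I$ is an interval and $f$ is a combination of a $(k+1,T)$-system $\ff$ of one of the following types:
\begin{itemize}
\item[(A)] for some $m\in\MM$ with $m^2\le T$, all combinations of $\ff$ are $m$-averages over $W_k$;
\item[(S)] for some $N\le T$, all combinations of $\ff$ are $N$-special sums over $W_k$.
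\end{itemize}
Each $W_k$ is stable under the maps $f\mapsto If$ and under multiplication by scalars in $[-1,1]$. Its elements satisfy $\|f\|_\infty\le2$. In both cases above, $If\succ T$, and $If$ is a sum of at most $T$ successive elements of $W_k$.

For a signed measure $x$ put
\[
p_k(x)=\sup_{f\in W_k}f(x)\le2\|x\|_1,\qquad\|x\|=\sup_k2^{-k}p_k(x).
\]
The norms $p_k$ increase with $k$ and are weak$^*$ lower semicontinuous. Interval projections are contractions for each of them. Let $\mathfrak X$ be the completion of the step functions under $\|\cdot\|$, and let
\[
K_0=\{x\in\mathcal P(\Delta):\|x-P_nx\|\to0\}\subset\mathfrak X .
\]

\begin{prop}\label{embed}
The space $\mathfrak X$ embeds isomorphically in $C(\omega^{\omega^\omega})$. The set $K_0$ is closed, convex, bounded and non-dentable. Every closed convex subset of $K_0$ is relatively weak$^*$ closed in $K_0$.
\end{prop}

\begin{proof}
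By induction, each $f\in W_k$ is either constant or has $\spec f\in\mathcal S_k$. For non-constant $f$, obtain $\tilde f$ by rounding each Haar coefficient of $d_nf$ towards zero to a multiple of $8^{-n}$. Since $\sum_{n\ge1}2^{n-1}8^{-n}<1/2$, we have $|\tilde f(x)-f(x)|\le p_1(x)/2$.

For each $n$ there are only finitely many possible functions $d_n\tilde f$. Let $\Gamma_k$ be the closure of the set of all these $\tilde f$ in the product of these finite sets. The map $\spec:\Gamma_k\to\mathcal S_k$ is continuous and finite-to-one, so it takes $\Gamma_k^{(\gamma)}$ into $\mathcal S_k^{(\gamma)}$. Thus $\Gamma_k$ is a countable compact set of step functions and $\Gamma_k^{(\omega^k+1)}=\varnothing$. Add the constant $1$ to $\Gamma_k$ as an isolated point.

A step function $x$ defines a continuous function $f\mapsto f(x)$ on $\Gamma_k$, whose norm lies between $\frac12p_k(x)$ and $\frac32p_k(x)$. Let $\Gamma$ be the one-point compactification of the disjoint union of the $\Gamma_k$. Multiplying by $2^{-k}$ on $\Gamma_k$, we obtain an isomorphic embedding of $\mathfrak X$ in $C(\Gamma)$. The set $\Gamma^{(\omega^\omega)}$ has at most one point, which proves the first assertion.

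A Cauchy sequence in $K_0$ converges weak$^*$ to a probability $x$. By lower semicontinuity it converges to $x$ in norm, and then $x\in K_0$. So $K_0$ is the closed convex hull of the normalized indicators of the cells. These form a dyadic tree in which siblings are at distance at least $1$. Hence $K_0$ is non-dentable.

Finally, a sequence converging weak$^*$ in $K_0$ converges boundedly and pointwise on $\Gamma$, hence weakly in $\mathfrak X$. The last assertion follows from Mazur's theorem.
\end{proof}

\begin{dfn}
A positive measure $\pi$ on $\Delta^k$ is a \emph{$k$-profile} of $e\in\mathcal P(\Delta)$ if for all $T$ and $\eps>0$ there is a $(k,T)$-system $\ff$ with $Z(\ff)\subset W_k$ and $\|\ff(e)-\pi^T\|_1<\eps$.
\end{dfn}

A profile has mass at most $1$, and $0$ is always a profile. For fixed $k$, the pairs $(e,\pi)$ as above form a weak$^*$ $G_\delta$ set.

\begin{lem}\label{profile}
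Every $e\in\mathcal P(\Delta)\setminus K_0$ has a non-zero $k$-profile for some $k$.
\end{lem}

\begin{proof}
The sequence $(P_ne)$ is not Cauchy, and $p_k\le2\|\cdot\|_1$ for all $k$. So there is a least $k$ such that
\[
\tau_k=\lim_n\sup\{f(e):f\in W_k,\ f\succ n\}>0 .
\]
Choose $f_n\in W_k$ with $f_n\succ n$ and $f_n(e)>\tau_k/2$. If $k=1$, then $f_n$ by itself forms a $(1,T_n)$-system with $T_n\ge n$.

If $k>1$, then for large $n$ we have $f_n=I_n\sum\eps_sf_s$, where $(f_s)$ is a $(k,T_n)$-system of type (A) or (S) and $I_n\subset(n,\infty)$. Thus $f_n$ is a sum of at most $T_n$ elements of $W_{k-1}$, all $\succ n$. Since $\tau_{k-1}=0$, we get $T_n\to\infty$. For any signs, $(\pm\frac12I_nf_s)_s$ is a $(k,T_n)$-system with combinations in $W_k$.

In both cases we obtain $(k,T_n)$-systems $\ff_n$ with $T_n\to\infty$, $Z(\ff_n)\subset W_k$, $\ff_n(e)\ge0$ and $\tau_k/4\le\|\ff_n(e)\|_1\le1$. Choose positive measures $\pi_n$ with $\pi_n^{T_n}=\ff_n(e)$. By coarsening, any weak$^*$ cluster point of $(\pi_n)$ is a non-zero $k$-profile of $e$.
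\end{proof}

\section{Vectors of small norm}

\begin{dfn}
An \emph{$L$-flat vector} is an average $\frac1L\sum_{r=1}^Ly_r$ of successive $y_r\in\mathcal Q$ with $\|y_r\|_1\le1$.

For $m\in\MM$, an \emph{$m$-vector} is a vector $u=\frac1m\sum_{r=1}^{m^2}z_r$ for which there are integers $1\le b_0<b_1<\cdots$ and $L_r\ge mb_{r-1}$ such that $z_r$ is $L_r$-flat and $\spec z_r\subset(b_{r-1},b_r]$.

Successive vectors $u_1,\dots,u_N$ form a \emph{dependent sequence} if each $u_i$ is an $m_i$-vector, where $m_i=\sigma(N,0,u_1,\dots,u_{i-1})$.
\end{dfn}

Let $g=\frac1m\sum h_l$ be an $m$-average, and let $y_1,\dots,y_n$ be successive with $\|y_r\|_1\le1$. The ranges of $h_l$ and $y_r$ meet for at most $m+n$ pairs $(l,r)$. Hence, for every interval $I$,
\begin{equation}\label{count}
\sum_r|Ig(y_r)|\le2+\frac{2n}m .
\end{equation}
We also note that every $f\in W_{k+1}\setminus W_k$ can be written as
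\begin{equation}\label{form}
f=\sum_{j=1}^{N'}Ig_j,\qquad f\succ N',
\end{equation}
where the $g_j$ are successive averages over $W_k$ of distinct sizes $m'_j$. For type (A) we have $N'=1$.

\begin{lem}\label{ris}
Fix $k$. If $m\in\MM$ is large enough, then every $m$-vector $u$ satisfies $p_k(u)\le13$, and
\[
|Ig(u)|\le\frac{13}{\min(m,m')}
\]
for every interval $I$ and every $m'$-average $g$ over $W_k$ with $m'\ne m$.
\end{lem}

\begin{proof}
Put $\phi(f)=\sum_r|f(z_r)|$, and let $n(f)$ be the number of intervals $(b_{r-1},b_r]$ which meet $\ran f$. Let $\ell=\log_2m$ and $A_k=(5\ell)^k$. We show by induction on $k$ that
\begin{equation}\label{basic}
\phi(f)\le A_k+\frac{12\,n(f)}m\qquad(f\in W_k).
\end{equation}
For $k=1$ we have $\phi(f)\le1$. Assume \eqref{basic} for $k$, and let $g=\frac1{m'}\sum f_{lp}$ be an $m'$-average over $W_k$. Since $\sum n(If_{lp})\le n(Ig)+m'^2$ and $12/m\le A_k$, we get
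\begin{equation}\label{small}
\phi(Ig)\le2m'A_k+\frac{12\,n(Ig)}{mm'} .
\end{equation}
On the other hand, \eqref{count} gives
\begin{equation}\label{large}
|Ig(z_r)|\le\frac2{L_r}+\frac2{m'} .
\end{equation}

Now let $f$ be as in \eqref{form}, and let $(b_{r_0-1},b_{r_0}]$ be the first interval meeting $\ran f$. Then $|f(z_{r_0})|\le2$ and $N'\le b_{r_0}$, so $N'/L_r\le1/m$ for $r>r_0$. For the terms with $r>r_0$, use \eqref{small} when $m'_j<m$ and \eqref{large} when $m'_j\ge m$. By \eqref{lac},
\[
\phi(f)\le2+\Big(4\ell A_k+\frac{6\,n(f)}m\Big)+n(f)\Big(\frac2m+\frac4m\Big)\le A_{k+1}+\frac{12\,n(f)}m .
\]
This proves \eqref{basic}.

Let $m$ be so large that $2\ell^2A_k\le m$. Since $n(f)\le m^2$, \eqref{basic} gives $p_k(u)\le13$. If $m'<m$, then $m'\le\ell$, and \eqref{small} gives $|Ig(u)|\le13/m'$. If $m'>m$, then $m'\ge m^2$, and \eqref{count} applied to the $z_r$ gives $|Ig(u)|\le4/m$.
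\end{proof}

\begin{prop}\label{dep}
Let $\eps_k(N)$ be the supremum of $p_k\big(\frac1N\sum_{i=1}^Nu_i\big)$ over all dependent sequences of length $N$. Then $\lim_N\eps_k(N)=0$ for every $k$.
\end{prop}

\begin{proof}
Let $v=\frac1N\sum u_i$. Since $m_i\ge N$, for fixed $k$ and large $N$ Lemma \ref{ris} applies to all the $u_i$, both for $k$ and for $k+1$. In particular $\eps_1(N)\le13/N$.

Assume the result for $k$. Fix $\kappa\in\MM$, and let $f$ be as in \eqref{form} with $f(v)\ne0$. Let $i_0$ be the first index with $f(u_{i_0})\ne0$. This index contributes at most $13/N$ to $|f(v)|$. Also $N'\le\max\spec u_{i_0}$, so $m_i\ge NN'$ for $i>i_0$. We divide the terms $\frac1NIg_j(u_i)$ with $i>i_0$ into three groups.

(1) $m'_j<\kappa$. The vector $\frac1N\sum_{i>i_0}u_i$ is an interval projection of $v$, and $|Ig_j(\cdot)|\le m'_j\,p_k(\cdot)$. By \eqref{lac} this group contributes at most $\kappa\,\eps_k(N)$.

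(2) $m'_j\ge\kappa$ and $m'_j\ne m_i$. For fixed $i$, Lemma \ref{ris} bounds the sum of the corresponding $|Ig_j(u_i)|$ by $26/\kappa+13N'/m_i$. So this group contributes at most $26/\kappa+13/N$.

(3) $m'_j\ge\kappa$ and $m'_j=m_i$. If $f$ is of type (A), there is at most one such term, and $|Ig_1(u_i)|=|f(u_i)|\le13$. Suppose that $f$ is of type (S), with code $(u'_l)$. Since $\sigma$ is injective, $m'_j=m_i$ forces $N'=N$, $j=i$ and $u'_l=u_l$ for $1\le l<i$. Hence $|g_i(u_i)|\le1/N$ for all indices $i$ in this group except the last one. Moreover $Ig_i\in\{0,g_i\}$ with at most two exceptions. For the at most three exceptional indices we have $|Ig_i(u_i)|\le13$, because $Ig_i\in W_k$. So this group contributes at most $40/N$.

It follows that $\eps_{k+1}(N)\le\kappa\,\eps_k(N)+26/\kappa+66/N$ for large $N$. Let $N\to\infty$ and then $\kappa\to\infty$.
\end{proof}

\section{Small perturbations detected by rigid systems}

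Throughout this section $D$ is a closed convex subset of $K_0$.

\begin{dfn}
A \emph{$(k,\delta)$-resolution} of $x\in D$ consists of a probability space $(\Xi,\PP)$ and weak$^*$ measurable maps $F$ and $\pi$ on $\Xi$ such that:
\begin{itemize}
\item[(i)] $F(\xi)\in\mathcal P(\Delta)$ and $\int F\,d\PP=x$;
\item[(ii)] $\int\rho F\,d\PP\in D$ for every bounded probability density $\rho$ on $\Xi$;
\item[(iii)] $\pi(\xi)$ is a $k$-profile of $F(\xi)$, and $\int\|\pi(\xi)\|_1\,d\PP>\delta$.
\end{itemize}
\end{dfn}

\begin{dfn}
Let $\ff$ be a $(k,T)$-system and $w$ a probability vector on $\Delta_T^k$. A combination $\sum\eps_sf_s$ is \emph{balanced} if $\sum\eps_sw_s=0$. The system $\ff$ is \emph{rigid}, with \emph{weight} $w$, if all its balanced combinations belong to $W_{2k+6}$.
\end{dfn}

The aim of this section is the following.

\begin{prop}\label{perturb}
Let $x\in D$ have a $(k,\delta)$-resolution. Let $\mathcal U$ be a weak neighbourhood of $\one$ in $L^1(\PP)$, $\lambda$ a finite positive measure on $\Delta$, and $\eps>0$. For every sufficiently large $T$ there are a bounded probability density $\rho\in\mathcal U$ and a rigid $(k,T)$-system $\ff$ such that $x'=\int\rho F\,d\PP$ satisfies
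\[
\|x'-x\|<\eps,\qquad\Sigma\ff(x')>\delta/33,\qquad|\ff|(\lambda)<\eps .
\]
\end{prop}

\begin{ntt}
Fix the resolution and $\lambda$. A \emph{density} means a bounded probability density on $\Xi$, and densities carry the weak topology of $L^1(\PP)$. Put $\Lambda(\xi)=F(\xi)+\overline{\pi(\xi)}$. Let $x_\rho$, $\pi_\rho$, $\Lambda_\rho$ be the integrals of $F$, $\pi$, $\Lambda$ against $\rho\,d\PP$. Put $\nu=\Lambda_\one+\lambda$, so that $\Lambda_\rho\le\|\rho\|_\infty\nu$.

For $0<\theta\le1$, a density $\rho$ and a $(k,T)$-system $\ff$ form a \emph{$(\theta,T,\eps)$-pair} if
\[
\|\ff(x_\rho)-\theta\pi_\rho^T\|_1<\eps\qquad\text{and}\qquad|\ff|(\nu)<\eps .
\]
We call $\eps$ the \emph{accuracy}. For fixed $\ff$ this is a convex and open condition on $\rho$, and it is preserved by coarsening.

Finally, $(k,T_p)$-systems $\bg_p$ are \emph{successive} if $T_1<T_2<\cdots$ and the members of $\bg_p$ are constant on the cells of $\Delta_{T_{p+1}}$.
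\end{ntt}

The first lemma adds many systems with a loss which does not depend on their number.

\begin{lem}\label{glue}
Let $(\rho_p,\bg_p)$, $p\le n$, be $(\theta,T_p,\eta)$-pairs with successive systems, and let $T\le T_1$. Suppose that
\begin{equation}\label{cross}
|\bg_q|(\Lambda_{\rho_p})<\eta\qquad(q\ne p).
\end{equation}
Then there are $(k,T)$-systems $\ff_p$ with $Z(\ff_p)\subset Z(\bg_p)$ such that $\ff=\sum_p\ff_p$ is a $(k,T)$-system, and both $(\rho_p,\ff_p)$ and $(\rho_p,\ff)$ are $(\theta/2,T,n\eta)$-pairs for every $p$.
\end{lem}

\begin{proof}
Let $\bg'_p$ be $\bg_p$ cut off $V_p=\{\sum_{q<p}|\bg_q|>1\}$. Considering at each point the last $p$ with $|\bg'_p|\ne0$, we see that $\sum_p|\bg'_p|\le2$. By \eqref{cross}, $\overline{\pi_{\rho_p}}(V_p)\le(n-1)\eta$. Hence
\[
\|\bg'_p(x_{\rho_p})-\theta\pi_{\rho_p}^{T_p}\|_1<n\eta .
\]
Also by \eqref{cross}, $\|\bg'_q(x_{\rho_p})\|_1<\eta$ for $q\ne p$. Take for $\ff_p$ the coarsening of $\frac12\bg'_p$ to $T$.
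\end{proof}

We shall always choose the pairs one after another. Then \eqref{cross} holds for $q>p$ as soon as the $q$-th accuracy is less than $\eta/\|\rho_p\|_\infty$. Only the case $q<p$ will need attention.

\begin{rem}[Free choice of sizes]
Suppose that we are choosing successive systems $\bg_1,\dots,\bg_N$. Before choosing $\bg_p$, we may pick any $u_{p-1}\in\mathcal Q$ with $u_{p-1}\succ T_p$ and put $m_p=\sigma(N,u_0,\dots,u_{p-1})$. Infinitely many values of $m_p$ are available in this way. Put $u_N=0$. Every $g_p\in Z(\bg_p)$ then satisfies $g_p(u_p)=0$. So if the combinations of each $\bg_p$ are $m_p$-averages over $W$ and belong to $W$, all sums $\sum_pg_p$ with $g_p\in Z(\bg_p)$ are $N$-special over $W$. We then say that the sizes are \emph{chosen freely}.
\end{rem}

The systems which define a profile need not be small with respect to $\nu$. We correct this by subtracting systems which have nearly the same weak limit but do not act on $F(\xi)$.

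\begin{lem}\label{pairing}
Let $\PP(A)>0$, $T\ge1$ and $\eps>0$, and let $\MM'\subset\MM$ be infinite. There are $m\in\MM'$ and a $(\frac12,T,\eps)$-pair $(\rho,\bg)$ such that $\rho$ vanishes outside $A$, and the combinations of $\bg$ are $m$-averages over $W_k$ and belong to $W_{k+1}$.
\end{lem}

\begin{proof}
Let $H$ and $H'$ be the Hilbert sums, indexed by $\Delta_T^k$, of copies of $L^2(\nu)$ and of $L^2(\PP)$ respectively. Call a sequence $(\ff_n)$ \emph{remote} if it is obtained by coarsening to $T$ a sequence of successive $(k,T_n)$-systems with combinations in $W_k$. In that case
\[
\|\ff_n(x_\rho)\|_1\le p_k(x_\rho-P_{T_n}x_\rho)\to0
\]
for every density $\rho$. Therefore the bounded sequence $\ff_n(F(\cdot))$ is weakly null in $H'$.

Let $\Phi\subset H$ be the set of weak limits of remote sequences, and let $\Phi_0$ be a countable norm dense subset of $\Phi$. A weakly convergent sequence in a Hilbert space has a subsequence such that every average of $j$ distinct terms is within $O(j^{-1/2})$ of the limit. For each $\varphi\in\Phi_0$ fix a remote sequence $(\ff^\varphi_n)$ such that $(\ff_n^\varphi,\ff_n^\varphi(F(\cdot)))$ has this property in $H\oplus H'$, with limit $(\varphi,0)$. For $m\in\MM$ let $\mathbf a_m^\varphi$ be the average of the $\ff_n^\varphi$ with $m^2<n\le m^2+m/2$. Since $\sum_{m\in\MM}1/m<\infty$, for almost every $\xi$ we have
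\[
\lim_m\mathbf a_m^\varphi(F(\xi))=0\qquad\text{for all }\varphi\in\Phi_0 .
\]

Fix such a $\xi\in A$. By the definition of a profile, there is a remote sequence $(\ff_n)$ with $\ff_n(F(\xi))\to\pi(\xi)^T$. We may assume that it converges weakly in $H$ to some $\psi\in\Phi$, with the averaging property above. Choose $\varphi\in\Phi_0$ close to $\psi$. Let $\mathbf b_m$ be an average of $m/2$ terms of $(\ff_n)$ lying beyond all the systems used in $\mathbf a_m^\varphi$, and put $\bg=\frac12(\mathbf b_m-\mathbf a_m^\varphi)$. If $\varphi$ is close enough to $\psi$ and $m\in\MM'$ is large, then $|\bg|(\nu)<\eps$ and
\begin{equation}\label{pt}
\|\bg(F(\xi))-\tfrac12\pi(\xi)^T\|_1<\eps .
\end{equation}
Moreover $\bg$ is the coarsening of a $(k,m^2)$-system whose combinations are means of $m$ successive elements of $W_k$, each bounded by $1$. That system is of type (A), so $Z(\bg)\subset W_{k+1}$.

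The systems $\bg$ obtained for the various $\xi$ form a separable set for the uniform norm, and \eqref{pt} is an open condition on $\bg$. So countably many of them suffice, and one of them satisfies \eqref{pt} on a set $B\subset A$ of positive measure. Take $\rho=\one_B/\PP(B)$.
\end{proof}

\begin{dfn}
A \emph{$\theta$-supply} is a rule which, given a density $\rho$, an open neighbourhood $\mathcal U$ of $\rho$, $T\ge1$ and $\eps>0$, produces a $(\theta,T,\eps)$-pair $(\rho',\ff)$ with $\rho'\in\mathcal U$. The vectors $\frac14(x_{\rho'}-x_\rho)$ are the \emph{increments} of the supply. The combinations of the systems $\ff$ are its \emph{combinations}.
\end{dfn}

In constructing a supply we may always work with a larger $T$ and coarsen at the end. Thus the conditions $T\ge m^2$ in (A) and $T\ge N$ in (S) can always be met.

\begin{lem}\label{first}
There is a $\frac14$-supply with combinations in $W_{k+2}$.
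\end{lem}

\begin{proof}
Partition $\Xi$, up to a null set, into sets $A_1,\dots,A_N$ of positive measure on which the finitely many bounded functions defining a basic neighbourhood of $\rho$ in $\mathcal U$ are almost constant. Put $\alpha_p=\int_{A_p}\rho\,d\PP$. Then $\sum\alpha_p\rho_p\in\mathcal U$ whenever each $\rho_p$ is a density vanishing outside $A_p$.

Let $T\ge N$ and $\eta=\eps/N$. Use Lemma \ref{pairing} to choose pairs $(\rho_p,\bg_p)$ with successive systems, $T_1\ge T$, freely chosen sizes, and $\rho_p$ vanishing outside
\[
\Big\{\xi\in A_p:\sum_{q<p}|\bg_q|(\Lambda(\xi))<\eta\Big\}.
\]
This set has positive measure if the earlier accuracies are less than $\eta\,\PP(A_p)/N$. Hence we can arrange \eqref{cross}. The system $\ff$ given by Lemma \ref{glue} is of type (S) over $W_{k+1}$. By convexity, $(\sum\alpha_p\rho_p,\ff)$ is the required pair.
\end{proof}

There are two ways of combining $n$ given $\theta$-supplies. In both, the systems are taken successive with $T_1\ge T$, and each supply may be selected after the earlier ones have been used.

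\smallskip
\textit{In series.} Put $\rho_0=\rho$. Apply the $l$-th supply at $\rho_{l-1}$, with accuracy $\eps$, to get $(\rho_l,\bg_l)$. As the neighbourhood use the set of densities in $\mathcal U$ which form a pair of accuracy $\eps$ with each of $\bg_1,\dots,\bg_{l-1}$. The output is $\rho_n$, together with the mean of the $\bg_l$ coarsened to $T$. This is a $\theta$-supply. Its increment is the \emph{sum} of the $n$ increments. Its combinations are \emph{means} $\frac1n\sum g_l$ with $g_l\in Z(\bg_l)$.

\smallskip
\textit{In parallel.} We may assume that $\mathcal U$ is convex. Put $\eta=\eps/n$. Apply every supply at $\rho$ to get pairs $(\rho_p,\bg_p)$ with $\rho_p\in\mathcal U$ and accuracy less than $\eta/\|\rho\|_\infty$. Then $|\bg_q|(\Lambda_\rho)<\eta$. So \eqref{cross} for $q<p$ only restricts $\rho_p$ to a neighbourhood of $\rho$, and can be arranged. The output is $\frac1n\sum\rho_p$, together with the system $\ff$ of Lemma \ref{glue}. This is a $\theta/2$-supply. Its increment is the \emph{mean} of the $n$ increments. Its combinations are \emph{sums} $\sum g_p$ with $g_p\in Z(\bg_p)$, and they are bounded by $1$.

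\begin{lem}\label{supplies}
Let $m\in\MM$, $L,b\ge1$ and $\gamma>0$.
\begin{itemize}
\item[(a)] There is a $\frac14$-supply whose combinations are $m$-averages over $W_{k+2}$ and belong to $W_{k+3}$.
\item[(b)] There is a $\frac18$-supply with combinations in $W_{k+4}$, each of whose increments is within $\gamma$, in $\mathfrak X$, of an $L$-flat vector $z\succ b$.
\item[(c)] There is a $\frac1{16}$-supply whose combinations are $m$-averages over $W_{k+4}$ and belong to $W_{k+5}$, each of whose increments is within $\gamma$, in $\mathfrak X$, of an $m$-vector $u\succ b$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Combine $m$ copies of the supply of Lemma \ref{first} in series. The resulting systems are of type (A).

(b) Combine in parallel $L$ supplies from (a), with freely chosen sizes. The resulting systems are of type (S) over $W_{k+3}$. Put $c_0=b$. Given $c_{p-1}$, shrink the $p$-th neighbourhood so that the $p$-th increment $y$ satisfies $\|P_{c_{p-1}}y\|<\gamma/2$. Since $4y\in K_0-K_0$, there is $c_p>c_{p-1}$ with $\|y-P_{c_p}y\|<\gamma/2$. As $\|y\|_1\le\frac12$, we have $\|(P_{c_p}-P_{c_{p-1}})y\|_1\le1$. So $y$ is within $\gamma$ of some $y_p\in\mathcal Q$ with $\|y_p\|_1\le1$ and $\spec y_p\subset(c_{p-1},c_p]$. Take $z=\frac1L\sum y_p$.

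(c) Combine in series $m$ supplies, each a parallel combination of $m$ supplies from (b). Put $b_0=b$. For the $r$-th of these $m^2$ supplies from (b), use the parameters $L_r=mb_{r-1}$, $b_{r-1}$ and $\gamma/m$. It gives a flat vector $z_r$, and we choose $b_r>b_{r-1}$ with $\spec z_r\subset(b_{r-1},b_r]$. The total increment is within $\gamma$ of the $m$-vector $\frac1m\sum z_r$. The combinations have the form $\frac1m\sum_lh_l$, where $\|h_l\|_\infty\le1$ and $h_l=\sum_{p\le m}f_{lp}$ with successive $f_{lp}\in W_{k+4}$. So the systems are of type (A).
\end{proof}

\begin{proof}[Proof of Proposition \ref{perturb}]
Choose $k_0$ with $2^{2-k_0}<\eps$. By Proposition \ref{dep}, choose $N$ with $4\eps_{k_0}(N)<\eps/2$. Let $T\ge N$, and let $\gamma>0$ be small. Shrink $\mathcal U$ so that it is convex and $\|\pi_\rho^T-\pi_\one^T\|_1<\gamma$ for the densities $\rho\in\mathcal U$.

At the density $\one$, combine in parallel $N$ supplies from Lemma \ref{supplies}(c), with final accuracy $\gamma$. For the $i$-th supply take $m_i=\sigma(N,0,u_1,\dots,u_{i-1})$ and $b$ beyond the ranges of $u_1,\dots,u_{i-1}$, and call $u_i$ the resulting $m_i$-vector. We obtain $\rho=\frac1N\sum\rho_i\in\mathcal U$, a $(k,T)$-system $\ff=\sum\ff_i$ as in Lemma \ref{glue}, and a dependent sequence $(u_i)$ with
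\[
\|x_{\rho_i}-x-4u_i\|\le4\gamma .
\]
Put $x'=x_\rho$. For $j\le k_0$ we have $2^{-j}p_j(x'-x)\le4\eps_{k_0}(N)+4\gamma$. For $j>k_0$ we have $2^{-j}p_j(x'-x)\le2^{2-k_0}$. So $\|x'-x\|<\eps$ if $\gamma$ is small. Since $(\rho,\ff)$ is a $(\frac1{32},T,\gamma)$-pair and $\|\pi_\one\|_1>\delta$, the other two inequalities also hold for small $\gamma$.

It remains to show that $\ff$ is rigid with weight $w=\pi_\one^T/\|\pi_\one\|_1$. Each $(\rho_i,\ff_i)$ is a $(\frac1{32},T,\gamma)$-pair. In particular $\|\ff_i(x)\|_1\le|\ff_i|(\nu)<\gamma$. Since $Z(\ff_i)\subset W_{k+5}$, we have $\|\ff_i(y)\|_1\le2^{k+5}\|y\|$ for every measure $y$. Therefore, for small $\gamma$,
\[
\big\|4\ff_i(u_i)-\tfrac1{32}\pi_\one^T\big\|_1\le(3+2^{k+7})\gamma\le\frac1N .
\]
It follows that every balanced combination of $\ff$ is an $N$-special sum over $W_{k+5}$, with code $0,u_1,\dots,u_N$.

Let $f=\sum\eps_sf_s$ be balanced, and put $a=\sum\eps_s^+w_s=\sum\eps_s^-w_s$. If $a>0$, the functions
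\[
f_{s,t}=a^{-1}\eps_s^+\eps_t^-(w_tf_s-w_sf_t),\qquad(s,t)\in\Delta_T^{2k},
\]
form a $(2k,T)$-system with sum $f$. In any combination of this system the coefficient of $f_s$ has modulus at most $|\eps_s|$, and the combination is balanced. If $a=0$, the system $(\eps_sf_s)$ has the same properties. In either case $f$ is a combination of a system of type (S) over $W_{2k+5}$, so $f\in W_{2k+6}$.
\end{proof}

\section{The main theorems}

\begin{lem}\label{edgar}
Let $D\subset K_0$ be closed and convex, with no extreme point. Then every $x\in D$ has a $(k,\delta)$-resolution for some $k$ and some rational $\delta>0$.
\end{lem}

\begin{proof}
Enumerate the Haar functions as $(h_n)$ and put $\psi(\mu)=\sum2^{-n}h_n(\mu)^2$. This function is weak$^*$ continuous and strictly convex on $\mathcal P(\Delta)$. Let $\Xi=[0,1]^{\mathbb N}$ with the product measure, and put $F_0=x$. Given a Borel map $F_n:[0,1]^n\to D$, call a Borel map $G:[0,1]^{n+1}\to D$ a \emph{continuation} of $F_n$ if its integral in the last variable is $F_n$ almost everywhere. Choose a continuation $F_{n+1}$ with
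\[
\mathbb E\psi(F_{n+1})>\sup_G\mathbb E\psi(G)-2^{-n}.
\]
The martingale $(F_n)$ converges weak$^*$, almost surely, to some $F$ with values in $\mathcal P(\Delta)$. If a density $\rho$ depends only on the first $n$ coordinates, then $\int\rho F\,d\PP=\int\rho F_n\,d\PP\in D$. By approximation in $L^1(\PP)$, the integral $\int\rho F\,d\PP$ lies in $D$ for every density $\rho$.

Suppose that $F\in K_0$ almost surely. Then $F\in D$ almost surely by Proposition \ref{embed}, and $F=\lim_jP_jF$ is norm measurable. Since $D$ has no extreme point, the selection theorem gives a measurable $y(\xi)\ne0$ with $F\pm y\in D$. Let $G=F\pm y$, with an independent random sign. Identifying the sign and the coordinates beyond the $n$-th with one copy of $[0,1]$, we see that $G$ is a continuation of $F_n$, for every $n$. Hence $\mathbb E\psi(G)\le\lim\mathbb E\psi(F_n)=\mathbb E\psi(F)$. This contradicts strict convexity.

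So $F\notin K_0$ with positive probability. By Lemma \ref{profile} there is $k$ such that $F(\xi)$ has a non-zero $k$-profile with positive probability. Select such a profile $\pi(\xi)$ measurably, and put $\pi(\xi)=0$ for the other $\xi$.
\end{proof}

\begin{thm}\label{main1}
The space $C(\omega^{\omega^\omega})$ contains a closed convex bounded non-dentable set with the KMP.
\end{thm}

\begin{proof}
By Proposition \ref{embed} it suffices to show that $K_0$ has the KMP. Suppose that a non-empty closed convex $D\subset K_0$ has no extreme point. We give $D$ the norm topology. By Lemma \ref{edgar} and Baire's theorem, there are $k$ and $0<\delta<1$ such that the set $G$ of points having a $(k,\delta)$-resolution is non-meagre. As $D$ is separable, there is a non-empty open $U\subset D$ such that $G$ is non-meagre in every non-empty open subset of $U$.

Put $\beta=\delta/66$. Let $O_{n,T}$ be the set of $x\in D$ for which there are rigid $(k,T_j)$-systems $\ff^j$, $1\le j\le n$, with $T_j\ge T$ and
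\[
\sum_j|\ff^j|\le2-2^{-n},\qquad\sum_j\Sigma\ff^j(x)>(n-1)\beta .
\]
These sets are open, $O_{0,T}=D$, and $O_{n,T}=\varnothing$ once $(n-1)\beta\ge2$. We reach a contradiction by showing, by induction on $n$, that every $O_{n,T}$ is dense in $U$.

Assume this for $n$. Let $U'\subset U$ be non-empty and open, and let $T_0\ge1$. Choose
\[
x\in G\cap U'\cap\bigcap_TO_{n,T}
\]
and fix a $(k,\delta)$-resolution of $x$. Let $\ff^{j,T}$, $j\le n$, witness that $x\in O_{n,T}$. Let $w^{j,T}$ be their weights, extended in any way to probability measures on $\Delta^k$. Taking limits in $T$ along a free ultrafilter, define
\[
\lambda=\text{weak}^*\text{-}\lim_T\sum_j\overline{w^{j,T}},\qquad c(y)=\lim_T\sum_j\Sigma\ff^{j,T}(y).
\]
The functional $c$ is linear on measures, $|c(y)|\le2\|y\|_1$, and $c(x)\ge(n-1)\beta$. In particular $\rho\mapsto c(\int\rho F\,d\PP)$ is weakly continuous on $L^1(\PP)$. Proposition \ref{perturb} gives $x'\in U'$ and a rigid $(k,T')$-system $\ff$, with $T'\ge T_0$, such that
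\[
c(x')>(n-1)\beta-\frac\beta2,\qquad\Sigma\ff(x')>2\beta,\qquad|\ff|(\lambda)<2^{-n-2}\beta .
\]
The clopen set $V=\{|\ff|>2^{-n-1}\}$ satisfies $\lambda(V)<\beta/2$.

For large $T$ let $\bg^{j,T}$ be $\ff^{j,T}$ cut off $V$. Let $r^{j,T}$ be the total weight of the deleted tuples, so that $\lim_T\sum_jr^{j,T}\le\lambda(V)$. When $r^{j,T}<1$ the system $\bg^{j,T}$ is rigid, its weight being the normalized restriction of the old one. Furthermore,
\[
\Sigma\bg^{j,T}-(1-r^{j,T})\,\Sigma\ff^{j,T}
\]
is a balanced combination of $\ff^{j,T}$. So it belongs to $W_{2k+6}$, and it is $\succ T$. Its value at $x'$ is therefore at most $p_{2k+6}(x'-P_Tx')$ in modulus, which tends to $0$ because $x'\in K_0$. Since $|\Sigma\ff^{j,T}(x')|\le1$, we conclude that
\[
\lim_T\sum_j\Sigma\bg^{j,T}(x')\ge c(x')-\lambda(V)>(n-2)\beta .
\]

Thus, for a suitable $T\ge T_0$, the $n+1$ systems $\ff,\bg^{1,T},\dots,\bg^{n,T}$ are rigid and their total value at $x'$ exceeds $n\beta$. The sum of their moduli is at most $1$ on $V$, and at most $2^{-n-1}+2-2^{-n}=2-2^{-n-1}$ off $V$. Hence $x'\in U'\cap O_{n+1,T_0}$, and the induction is complete.
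\end{proof}

\begin{rem}
By Schachermayer's theorem, every strongly regular closed convex subset of $K_0$ has the RNP. So $K_0$ also has the property of Odell's example mentioned in the Introduction.
\end{rem}

\begin{thm}\label{main2}
Let $\Omega$ be a compact Hausdorff space. The RNP and the KMP are equivalent on the subsets of $C(\Omega)$ if and only if $\Omega^{(\omega^\omega)}=\varnothing$. In particular they are equivalent on the subsets of $C(\alpha)$ if and only if $\alpha<\omega^{\omega^\omega}$.
\end{thm}

\begin{proof}
If $\Omega^{(\omega^\omega)}=\varnothing$, then $\Omega^{(\omega^k)}=\varnothing$ for some $k<\omega$, by compactness. A separable subset of $C(\Omega)$ lies in $C(\Omega')$ for some metrizable continuous image $\Omega'$ of $\Omega$. The derived sets of $\Omega'$ are contained in the images of those of $\Omega$, so $C(\Omega')$ embeds in $C(\omega^{\omega^k})$. The equivalence follows from \cite{PP}, or from Theorem \ref{compact}.

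Now let $\Omega^{(\omega^\omega)}\ne\varnothing$. By Theorem \ref{main1} it suffices to embed $C(\omega^{\omega^\omega})$ in $C(\Omega)$, which is standard. If $\Omega$ is not scattered, it maps onto $[0,1]$ \cite[\S8]{Se}, and $C(\Omega)$ contains every separable Banach space.

If $\Omega$ is scattered, it is zero-dimensional. We check by induction on the countable ordinal $\gamma$ that a zero-dimensional compact space with a point $t$ in its $\gamma$-th derived set maps onto $[1,\omega^\gamma]$. For $\gamma>0$, take a non-decreasing sequence $(\gamma_n)$ with $\sup(\gamma_n+1)=\gamma$. Choose disjoint clopen sets $U_n$, not containing $t$, with $U_n^{(\gamma_n)}\ne\varnothing$. Map $U_n$ onto $[1,\omega^{\gamma_n}]$, and map the remaining points to the point at infinity of the disjoint union of these intervals. This one-point compactification is $[1,\omega^\gamma]$.
\end{proof}

\begin{thm}\label{main3}
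The RNP and the KMP are equivalent on the subsets of every order continuous Banach lattice. Among $\sigma$-order complete Banach lattices this characterizes order continuity.
\end{thm}

\begin{proof}
The first assertion is contained in Theorem \ref{compact}. A $\sigma$-order complete Banach lattice which is not order continuous contains $\ell_\infty$ \cite[1.a.7]{LT}. It therefore contains $C(\omega^{\omega^\omega})$, and Theorem \ref{main1} applies.
\end{proof}

\textbf{Problem}. Suppose that a Banach lattice contains a closed convex bounded set with the KMP and without the RNP. Must it contain $C(\omega^{\omega^k})$ for every $k<\omega$?

\end{document}
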